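\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\newcommand{\h}{\mathrm{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
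\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sT}{\mathsf{T}}

\title[Subconvex bounds for $\U_{n+1}\times\U_n$]{Spectral subconvexity for $\U_{n+1}\times\U_n$:\\ uniformity in the rank and gains near the walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(\pi,\sigma)$ be a tempered cuspidal pair on $\U_{n+1}\times\U_n$, with $\U_n$ anisotropic, that varies at one archimedean place without conductor dropping. Nelson proved that
\[
L(\pi\times\sigma,1/2)\ll C(\pi\times\sigma)^{1/4-\delta}
\]
with $\delta$ of order $n^{-5}$. We show that every $\delta<1/(256\,n(n+1))$ is admissible. If $m$ of the $n+1$ archimedean parameters of $\pi$ have a near neighbour among the others, then so is every $\delta<m/(104\,n(n+1))$. Thus $\delta$ has order $1/n$ once a positive proportion of the parameters have such a neighbour, even when $\sigma$ is fixed. The underlying period bounds require no approximation to the Ramanujan conjecture. The proofs use test vectors adapted to the clustering of the parameters, and a transversality estimate in about $n/2$ directions at once.
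\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Branching coefficients}
Let $E/F$ be a quadratic extension of number fields, let $\A$ be the adele ring of $F$, and let $V=W\oplus Ee$ be an orthogonal decomposition of a nondegenerate hermitian space of dimension $n+1\geq2$. Put $G=\U(V)$, $H=\U(W)$ and $[H]=H(F)\backslash H(\A)$. We assume throughout that $W$ is anisotropic, so that $[H]$ is compact. We fix a finite set $S$ of places that contains the archimedean ones and is large enough in the sense of \cite[\S3.6]{N1}.

We consider unitary cuspidal automorphic representations $\pi$ of $G$ and $\sigma$ of $H$ that are unramified outside $S$, tempered in $S$, and admit a nonzero $H(\A)$-map $\pi\to\sigma$. By multiplicity one, there is a number $\cL(\pi,\sigma)\geq0$ such that
\begin{equation}\label{eq:period}
\Big|\int_{[H]}\varphi\overline\Psi\Big|^2=\cL(\pi,\sigma)\,|\cQ(\varphi\otimes\Psi)|,\quad
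\cQ(\varphi\otimes\Psi):=\int_{H(F_S)}\langle y\varphi,\varphi\rangle\langle\Psi,y\Psi\rangle\,dy,
\end{equation}
for all smooth $\varphi\in\pi$ and $\Psi\in\sigma$ unramified outside $S$ \cite[\S3.7]{N1}. For everywhere tempered pairs, Beuzart-Plessis, Chaudouard and Zydor \cite{BCZ} proved that $\cL(\pi,\sigma)$ equals, up to harmless factors, the central value $L(\pi\times\sigma,1/2)$ of the Rankin--Selberg $L$-function of the base changes of $\pi$ and $\sigma^\vee$.

\subsection{The family}
Fix an archimedean place $\fq$. Put $d=[F_\fq:\R]$ and $|x|_\fq=|x|^d$. Let $\lambda_1,\dots,\lambda_{n+1}$ and $\mu_1,\dots,\mu_n$ be the archimedean Satake parameters of $\pi_\fq$ and $\sigma_\fq$ \cite[\S7.5]{N1}. We write $\mathcal F_T$ for the set of pairs as above that satisfy three further conditions.
\begin{enumerate}[(a)]
\item At finite places of $S$, both representations have nonzero vectors invariant under fixed compact open subgroups. At archimedean places other than $\fq$, they belong to fixed finite sets.
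\item The pair $(\pi_\fq,\sigma_\fq)$ is orbit-distinguished: some point of the coadjoint multiorbit of $\pi_\fq$ restricts to a point of that of $\sigma_\fq$.
\item The largest of the $|\lambda_i|_\fq$ and $|\mu_j|_\fq$ is $T$, and $|\lambda_i-\mu_j|_\fq\gg T$ for all $i,j$.
\end{enumerate}
The analytic conductor then satisfies $C(\pi\times\sigma)\asymp T^{2n(n+1)}$, so the convexity bound is $T^{n(n+1)/2+\eps}$. This is the family of \cite[\S1.3]{N1}, except that we do not ask $G$ to be compact at the other archimedean places.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $(\pi,\sigma)\in\mathcal F_T$ with $T$ large enough.
\begin{enumerate}[(i)]
\item For each fixed $\delta<\max\big(\frac1{128},\frac1{4n+6}\big)$,
\[
\cL(\pi,\sigma)\ll T^{n(n+1)/2-\delta}.
\]
\item For each fixed $\eps>0$,
\[
\cL(\pi,\sigma)\ll T^\eps\prod_{i=1}^{n+1}\Big(T^{\,n-1/26}+\prod_{j\neq i}|\lambda_i-\lambda_j|_\fq\Big)^{1/2}.
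\]
\end{enumerate}
\end{theorem}

Nelson \cite[Theorem 1.1]{N1} proved the bound in (i) for
\[
\delta<\frac{1-2\vartheta}{2(A+1-2\vartheta)},\qquad A=\big(2(n+1)^2-n+\tfrac12\big)(n+1),
\]
assuming that $\sigma$ is $\vartheta$-tempered at split places with $\vartheta<1/2$. Even for $\vartheta=0$ that saving decays like $n^{-3}$, and for $n=1,2,3,4$ it is the reciprocal of $32,101,238,467$. Part (i) replaces these numbers by $10,14,18,22$, does not decay with $n$, and involves no $\vartheta$. The saving in (ii) can grow linearly with $n$.

\begin{corollary}\label{cor:main}
Suppose also that $\pi$ and $\sigma$ are everywhere tempered. Let $m$ be the number of indices $i$ such that $|\lambda_i-\lambda_j|_\fq\leq T^{25/26}$ for some $j\neq i$. Then $L(\pi\times\sigma,1/2)\ll C(\pi\times\sigma)^{1/4-\delta}$ for each fixed
\[
\delta<\frac1{2n(n+1)}\max\Big(\frac1{128},\ \frac1{4n+6},\ \frac m{52}\Big).
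\]
\end{corollary}

\begin{proof}
We have $L(\pi\times\sigma,1/2)\ll T^\eps\cL(\pi,\sigma)$ by \cite{BCZ}; see the proof of \cite[Corollary 1.2]{N1}. In Theorem \ref{thm:main}(ii), every factor is $O(T^{n/2})$, and $m$ of them are $O(T^{n/2-1/52})$.
\end{proof}

\begin{remark}
Part (ii) does not depend on whether $\pi$ or $\sigma$ has the larger parameters. If the $\lambda_i$ come in close pairs, however far apart the pairs are, we obtain any $\delta<1/(104n)$. The same holds when a fixed pair is twisted in the $t$-aspect. If $\sigma$ is fixed and the parameter of $\pi$ moves along the ray through $(1,\dots,1,-n)$, with $n\geq2$, we obtain any $\delta<1/(104(n+1))$. If each inner product in (ii) exceeds $T^{n-1/26}$, the bound reads
\[
\cL(\pi,\sigma)\ll T^\eps\prod_{i<j}|\lambda_i-\lambda_j|_\fq .
\]
The right side is essentially the Plancherel density at $\pi_\fq$, which is the size of the smallest family that archimedean localization can isolate.
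\end{remark}

\begin{remark}
One would like to have $\delta\gg1/n$ in Corollary \ref{cor:main} for all of $\mathcal F_T$. We do not prove this. When all gaps $|\lambda_i-\lambda_j|_\fq$ have size $T$, as they must if $G(F_\fq)$ is compact, part (ii) gives only convexity, and we are left with the exponent of order $n^{-2}$ from part (i). The constants $26$ and $128$ have not been optimized.
\end{remark}

\subsection{Related results}
For $n=1$, much stronger bounds are known, for instance from the work of Good \cite{Go}, Iwaniec--Sarnak \cite{IS} and Jutila--Motohashi \cite{JM}. Blomer and Buttcane \cite{BB} treated the spectral aspect on $\GL_3$ away from the walls.

In general rank, our starting point is Nelson's paper \cite{N1}, which builds on the orbit method of Nelson and Venkatesh \cite{NV}. The idea of averaging over a centralizer in $H$ on the geometric side is due to Marshall \cite{Ma}, who obtained an exponent $\delta\asymp n^{-4}$ in the depth aspect away from the walls. (In this paragraph $\delta$ is normalized as in Corollary \ref{cor:main}.) Hu and Nelson \cite{HN} treated horizontal aspects, and Nelson \cite{N2} treated standard $L$-functions, both with $\delta\asymp n^{-5}$. For $\GL_{n+1}\times\GL_n$ over $\mathbb Q$, with the form on $\GL_n$ fixed, Yang \cite{Ya} obtained $\delta\asymp n^{-4}$, and $\delta\asymp n^{-3}$ in the tempered $t$-aspect.

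It is observed in \cite[\S2.2]{N1} that the family used there becomes wider, in terms of the $\lambda_i$, when parameters collide. Part (ii) comes from narrowing it again. Like the method of Bernstein and Reznikov \cite{BR}, its proof uses no Hecke operators.

\subsection{Proof sketch}
Let $\tau$ be a point of the coadjoint orbit of $\pi_\fq$ whose restriction $\tau_H$ lies in that of $\sigma_\fq$. The test function of \cite{N1} lives on the $T^{-1/2}$-neighbourhood of a bounded piece of the centralizer $G_\tau$. When eigenvalues of $\tau$ cluster, $G_\tau$ contains long and nearly unipotent pieces. We use such a piece, and this divides the size of the family by its volume.

A long piece of $G_\tau$ does not preserve a round neighbourhood of $\tau$. We therefore construct a distorted cell, of symplectic volume one, that it does preserve. A pigeonhole argument applied to the relative character asymptotics of \cite{NV} yields a vector that is localized in this cell and has a large local period.

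The geometric side now has $T^{O(n)}$ terms. The same is true for an amplifier of length $T^\delta$ with $\delta$ independent of $n$. So we need to save a power of $T$ proportional to $n$ in each term, whereas the volume bound of \cite{N1} saves $T^{-1/2}$. We show that the transversality problem asks for approximate factorizations $\alpha\beta\approx\Pi$ of one polynomial $\Pi$ of degree at most $2n$. The roots of $\alpha$ and $\beta$ must lie in a small sublevel set of $\Pi$, which we control by logarithmic potential theory. On the other hand, the centralizer $H_{\tau_H}$ moves $\alpha$ or $\beta$ in more than $n/2$ independent directions.

\subsection{Organization}
In \S\ref{sec:prelim} we list the results that we quote. The main local result is stated in \S\ref{sec:local}, and Theorem \ref{thm:main} is deduced from it in \S\ref{sec:amp}--\S\ref{sec:reduction}. The test vectors are constructed in \S\ref{sec:norms}--\S\ref{sec:vectors}, and the volume bounds are proved in \S\ref{sec:volume}.

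\section{General preliminaries}\label{sec:prelim}

\subsection{Notation}
Implied constants may depend on the data defining the family, including $n$, and on quantities declared fixed. They never depend on $T,\pi,\sigma$. We put $\h=T^{-1/d}$, and call a quantity \emph{negligible} if it is $O(\h^N)$ for every fixed $N$. We write $|\cdot|$ for fixed Euclidean norms. For polynomials of bounded degree this is the norm of the coefficient vector, so that $|\alpha\beta|\asymp|\alpha||\beta|$. For a convex body $\Lambda$, we write $O(\Lambda)$ for a bounded dilate. Dimensions of Lie groups and Lie algebras are real dimensions.

Except in \S\ref{sec:amp}--\S\ref{sec:reduction}, we work at $\fq$ and omit it from the notation. Thus $G$ is $\GL_{n+1}(\R)$, $\GL_{n+1}(\C)$ or a real unitary group, acting on $\C^{n+1}$. The subgroup $H$ is the stabilizer of $e$ and of the covector $e^*$ that vanishes on $W$ and satisfies $e^*e=1$. The function
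\[
t(g):=(e^*ge)(e^*g^{-1}e)
\]
is bi-$H$-invariant, and is defined over $F$. We put $(Y,\xi)=\operatorname{Re}\tr(Y\xi)$ and identify $\xi\in\fg$ with the character $Y\mapsto e^{i(Y,\xi)}$. Restriction to $\fh$ is then the compression $\xi\mapsto\xi_H$ to $W$. We write $g\xi$ for $\Ad(g)\xi$.

\subsection{Quoted results}\label{sec:inputs}
We use three groups of facts from \cite{NV}, in the form recorded in \cite{N1}.

\smallskip
\noindent\textbf{(A) Stability} \cite[\S11, \S14.1--14.2]{N1}. Let $\mathcal O_\pi,\mathcal O_\sigma$ be the coadjoint multiorbits. There is $\tau\in\h\mathcal O_\pi$ with $\tau_H\in\h\mathcal O_\sigma$ that lies in a fixed compact subset of the open set on which
\[
P(X):=\det(X-\tau)\quad\text{and}\quad Q(X):=\det(X-\tau_H)
\]
are coprime. On that open set, $\tau\mapsto(P,Q)$ is a principal $H$-bundle over its image. The roots $a_1,\dots,a_{n+1}$ of $P$ satisfy $|a_i-a_j|^d\asymp|\lambda_i-\lambda_j|_\fq/T$.

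The following consequences hold uniformly, by compactness. Since $e^*(X-\tau)^{-1}e=Q/P$, both $e$ and $e^*$ are cyclic for $\tau$. The centralizers $\fg_\tau$ and $\fh_{\tau_H}$ consist of polynomials in $\tau$ and $\tau_H$. The annihilator of $[\fh,\tau]$ is $\fg_\tau\oplus\fh_{\tau_H}$. If $s\in H$ and $s\tau-\tau$ is small, then $s=\exp Y$ with $Y\in\fh$ and $|Y|\asymp|s\tau-\tau|$.

\smallskip
\noindent\textbf{(B) The Kirillov formula} \cite[\S7.6, \S10.4, \S13.3]{N1}. Near the origin, the character of $\pi$ in exponential coordinates is a fixed smooth multiple of the Fourier transform of the symplectic measure on $\mathcal O_\pi$. The infinitesimal character of $\pi$ is that of $\mathcal O_\pi$, and likewise for $\sigma$. The symplectic measures on the sets $\h\mathcal O_\pi$ have uniformly polynomial growth. Near $\tau$, the set $\h\mathcal O_\pi$ is a graph over $\tau+[\fg,\tau]$, and its measure is comparable to Lebesgue measure.

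\smallskip
\noindent\textbf{(C) Relative characters} \cite[\S3.5, \S12.3, \S12.5]{N1}. There is an $H$-map $\ell:\pi\to\sigma$ with $|\cQ(v\otimes u)|=|\langle\ell v,u\rangle|^2$. For a smoothing operator $K$ on $\pi$, put $\theta(K)=\sum_v\langle\ell Kv,\ell v\rangle$. Here $v$ runs over an orthonormal eigenbasis of $\Delta=1-\sum Y^2$, where $Y$ runs over a fixed basis of $\fg$. For some fixed $N_0$,
\begin{equation}\label{eq:apriori}
\theta(K)\ll\|\Delta^{N_0}K\Delta^{N_0}\|,\qquad\text{and in particular}\qquad\|\ell v\|\ll\|\Delta^{N_0}v\|.
\end{equation}
We also have $\theta(K_1K_2^*)=\sum_v\langle\ell K_1v,\ell K_2v\rangle$.

Fix a nonnegative $a_0\in C_c^\infty(\fg)$ with $a_0(0)>0$, and put $a(\xi)=a_0(\h^{-2/5}(\xi-\tau))$. With $\chi$ a fixed small cutoff equal to $1$ near the origin, put
\begin{equation}\label{eq:op}
\Op(a)=\h^{-\dim\fg}\int_\fg\int_\fg\chi(Y)a(\omega)e^{-i(Y,\omega)/\h}\pi(\exp Y)\,d\omega\,dY .
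\end{equation}
Up to a fixed constant and a sign, $\theta(\Op(a))$ has an asymptotic expansion $\sum_j\h^j\int_H(\mathcal D_ja)(s\tau)\,ds$, where $\mathcal D_0=1$ and $\mathcal D_j$ is a fixed differential operator of order at most $2j$. The first term dominates, so
\begin{equation}\label{eq:relchar}
|\theta(\Op(a))|\asymp\h^{\frac25\dim\fh}.
\end{equation}

\section{Statement of the main local result}\label{sec:local}

For a function $f$ on a group, we put $f^*(g)=\overline{f(g^{-1})}$.

\begin{theorem}\label{thm:local}
Fix $0\leq c<1/26$ and $\eps>0$. Let $(\pi,\sigma)$ be the component at $\fq$ of an element of $\mathcal F_T$, with $T$ large, and put
\[
\cN=\prod_{i=1}^{n+1}\Big(T^{\,n-c}+\prod_{j\neq i}|\lambda_i-\lambda_j|_\fq\Big)^{1/2}.
\]
There exist a number $\nu>0$, a bounded measurable function $f$ supported on a compact set $J\subset G$, a compact set $\cZ\subset H$ with a probability measure $dz$, a measurable function $\psi:\cZ\to\U(1)$, and smooth vectors $v\in\pi$, $u_0\in\sigma$ of norm at most one, such that
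\[
u:=\int_\cZ\psi(z)\sigma(z)u_0\,dz\quad\text{and}\quad\cV(g):=\int_\cZ1_{JJ^{-1}H}(zg)\,dz
\]
have the following properties. Here $\Omega$ is a fixed compact subset of $G$.
\begin{enumerate}[(i)]
\item $|\cQ(\pi(f)v\otimes u)|\gg T^{-\eps}\nu$.
\item $\int_H|f*f^*|(gy)\,dy\ll T^\eps\nu\cN$ for all $g\in G$.
\item There are $M\geq1$ and $g_1,\dots,g_M\in G$ such that
\[
\cV\ll1_{\Omega H}+\frac1M\sum_{j=1}^M1_{g_j\Omega H}.
\]
\item If $c=0$, then $\cV$ is supported on $\Omega H$, and with $k=\lfloor n/2\rfloor+1$,
\[
\cV(g)\ll T^\eps\min\bigg(\frac{T^{-1/2}}{|1-t(g)|_\fq^{1/2}},\ \frac{T^{-k(k+1)/(8n)}}{|1-t(g)|_\fq^{k}}\bigg).
\]
\end{enumerate}
\end{theorem}

Parts (i) and (ii) are proved in \S\ref{sec:vectors}, and parts (iii) and (iv) in \S\ref{sec:volume}. The first bound in (iv) is a consequence of Nelson's volume bound, and is used only for the exponent $1/(4n+6)$.

\section{Constructing an amplifier}\label{sec:amp}

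In this section we work at a split finite place outside $S$, with ring of integers $\fo$, uniformizer $\varpi$ and residue field of large order $q$. Thus $(G,H)=(\GL_{n+1},\GL_n)$ and $K=\GL_{n+1}(\fo)$, and the groups $K$ and $K\cap H$ have volume one. Let $\pi$ and $\sigma$ be any unramified irreducible unitary representations, and let $u_0\in\sigma$ be a spherical unit vector. For $f$ in the spherical Hecke algebra of $G$, let $\lambda_\pi(f)$ be its eigenvalue, and put
\[
m_j(f)=\int_Hf(\varpi^jy)\langle\sigma(y)u_0,u_0\rangle\,dy,\qquad m(f)=\sum_{j\in\mathbb Z}m_j(f)1_{\varpi^jK}.
\]

\begin{lemma}\label{lem:amp}
There is an element $C$ of the spherical Hecke algebra such that
\[
\lambda_\pi(C)\geq1/4,\qquad\|C\|_{L^1}\ll q^n,\qquad m_j(C)=0,\qquad m_j(C*C^*)\ll1\quad(j\in\mathbb Z).
\]
Every $g$ in the support of $C$ is such that $\varpi g$ and $\varpi g^{-1}$ have entries in $\fo$.
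\end{lemma}

The lower bound rests on the relation between a Hecke operator and its product with its adjoint, as in \cite{IS,HRR}. Subtracting $m(f)$ is what removes any hypothesis on $\sigma$.

\begin{proof}
Let $\sT$ be $q^{-n/2}$ times the characteristic function of $K\operatorname{diag}(\varpi,1,\dots,1)K$. Put
\[
A=\sT-m(\sT),\qquad B=A*A^*-m(A*A^*).
\]
Then $m(A)=m(B)=0$. Since $\|m(f)\|_{L^1}\leq\|f\|_{L^1}$, both $A$ and $B$ have the stated size and support.

Let $\bar\sigma$ be the complex conjugate of $\sigma$, and put $\Phi_f(g)=\int_Hf(y^{-1}g)\bar\sigma(y)u_0\,dy$. Unfolding gives
\begin{equation}\label{eq:Phi}
\Phi_f(\varpi^j)=m_j(f)u_0,\qquad m_j(f*f^*)=\int_{H\backslash G}\langle\Phi_f(\varpi^jg),\Phi_f(g)\rangle\,dg.
\end{equation}
We view $\Phi_f$ as a function of the lattice $\sL=g\fo^{n+1}$, and put $u_\sM=\bar\sigma(y)u_0$ for a lattice $\sM=y\fo^n$ in $W$. Let $\sL^-=\sL\cap W$, let $\sL^+$ be the projection of $\sL$ to $W$, and let $\sL_e$ be the intersection of $\sL$ with the line through $e$. Then $\sL^+/\sL^-\cong e^*(\sL)/e^*(\sL_e)$. We say that $\sL$ has \emph{type} $(k,b)$ if this quotient is $\fo/\varpi^k$ and $e^*(\sL)=\varpi^b\fo$.

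The lattices of a given type form one $H$-orbit. For $k\geq1$, the corresponding subset of $H\backslash G$ has volume $(q^n-1)q^{n(k-1)}$, the number of surjections $\sL^+\to\fo/\varpi^k$. Replacing $f$ by $f-m(f)$ erases the values of $\Phi_f$ with $k=0$ and keeps the others.

We have $\Phi_\sT(\sL)=q^{-n/2}\sum u_\sM$, summed over all $\sM$ such that $\sM\oplus\fo e$ contains $\sL$ with index $q$. That index is $[\sM:\sL^+]q^{k+b}$, with $b\geq0$. So $\Phi_A(\sL)=q^{-n/2}u_{\sL^+}$ on type $(1,0)$, and $\Phi_A$ vanishes elsewhere. By \eqref{eq:Phi}, $m(A*A^*)=(1-q^{-n})1_K$. Hence
\[
\lambda_\pi(B)=|\lambda_\pi(A)|^2-1+q^{-n},
\]
and one of $|\lambda_\pi(A)|$, $|\lambda_\pi(B)|$ is at least $1/4$. We take for $C$ the corresponding operator, times a scalar of modulus one.

It remains to show that $\Phi_B$ has $L^2$-norm $O(1)$. We have
\[
\Phi_{A*\sT^*}(\sL)=q^{-n}\sum u_{\sL_1^+},
\]
summed over sublattices $\sL_1\subset\sL$ of index $q$ and type $(1,0)$. Suppose that $\sL$ has type $(k,b)$ with $k\geq1$. The kernel of $\sL\to e^*(\sL)/\varpi e^*(\sL)$ contains $\sL_e$ and has type $(k-1,b+1)$. Any other sublattice of index $q$ has type $(k,b)$ if it contains $\sL_e$, and type $(k+1,b)$ if not. So for $k\geq1$ the sum is empty except in two cases. On type $(2,-1)$ it has one term. On type $(1,0)$, the lattice $\sL_1^+$ runs over the sublattices of index $q$ in $\sL^+$ other than $\sL^-$, and we get
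\[
\Phi_{A*\sT^*}(\sL)=q^{-n}(\mu u_{\sL^+}-u_{\sL^-}).
\]
Here $\mu$ is the eigenvalue on $\bar\sigma$ of summation over sublattices of index $q$.

On the other hand, $A^*=\sT^*-m(\sT^*)$, and $m(\sT^*)=q^{-n/2}(\mu1_K+\mu'1_{\varpi^{-1}K})$ with $|\mu'|=1$. The terms containing $\mu$ therefore cancel in $\Phi_B$. So $\Phi_B\ll q^{-n}$, and $\Phi_B$ is supported on $O(1)$ types, all with $k\leq2$. Their total volume is $O(q^{2n})$.
\end{proof}

\section{Reduction of the main theorem to the local result}\label{sec:reduction}

Here we prove Theorem \ref{thm:main}, assuming Theorem \ref{thm:local}. The symbol $\eps$ may change from line to line.

\subsection{The pretrace inequality}
At $\fq$ we take $f,v,u,u_0$ from Theorem \ref{thm:local}. At each other $\fp\in S$ there are unit vectors $v_\fp,u_\fp$ and a fixed function $f_\fp\in C_c^\infty(G(F_\fp))$ with $|\cQ(\pi(f_\fp)v_\fp\otimes u_\fp)|\gg1$. For finite $\fp$ this is \cite[Lemma 5.2]{N1}. For archimedean $\fp$ there are finitely many pairs of representations, $\cQ$ is nonzero for each \cite[\S3.5]{N1}, and an approximate identity will do. Outside $S$ we take spherical unit vectors.

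This defines $\varphi\in\pi$ and $\Psi,\Psi_0\in\sigma$, of norm at most one, where $\Psi$ and $\Psi_0$ have components $u$ and $u_0$ at $\fq$. By Cauchy--Schwarz,
\begin{equation}\label{eq:Psi}
|\Psi(x)|^2\leq\int_\cZ|\Psi_0(xz)|^2\,dz .
\end{equation}

Let $\mathbf A$ belong to the spherical Hecke algebra away from $S$. Let $\mathbf f$ be the product of $f$, the $f_\fp$ and $\mathbf A$, and put $\mathbf F=\mathbf f*\mathbf f^*$. For $\Gamma\subset G(F)$ stable under inversion and under $H(F)\times H(F)$, put
\[
I(\Gamma)=\int_{[H]}\int_{[H]}\overline{\Psi(x)}\Psi(y)\sum_{\gamma\in\Gamma}\mathbf F(x^{-1}\gamma y)\,dx\,dy .
\]
The period of $\pi(\mathbf f)\varphi$ against $\overline\Psi$ is the integral over $g\in G(F)\backslash G(\A)$ of $\varphi(g)$ times $\int_{[H]}\overline{\Psi(x)}\sum_\gamma\mathbf f(x^{-1}\gamma g)\,dx$. By Cauchy--Schwarz, its squared modulus is $O(I(G(F)))$. So \eqref{eq:period} and Theorem \ref{thm:local}(i) give
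\begin{equation}\label{eq:pretrace}
\nu\,|\lambda_\pi(\mathbf A)|^2\cL(\pi,\sigma)\ll T^\eps I(G(F)).
\end{equation}

\subsection{Two estimates for the geometric side}
Let $\mathbf F^\fq$ be the component of $\mathbf F$ away from $\fq$, and put $w(g)=\int_{H(\A^\fq)}|\mathbf F^\fq|(gy)\,dy$.

\begin{lemma}\label{lem:schur}
We have
\[
I(\Gamma)\ll T^\eps\nu\cN\sup_{x\in H(\A)}\sum_{\gamma\in\Gamma/H(F)}\cV(x_\fq^{-1}\gamma)\,w(x^{-1}\gamma).
\]
\end{lemma}

\begin{proof}
The kernel $\sum_\gamma|\mathbf F|(x^{-1}\gamma y)$ is symmetric in $x$ and $y$. Using $2|\Psi(x)\Psi(y)|\leq|\Psi(x)|^2+|\Psi(y)|^2$, unfolding, and applying \eqref{eq:Psi}, we get
\[
|I(\Gamma)|\leq\int_{[H]}|\Psi_0(x)|^2\int_\cZ\sum_{\gamma\in\Gamma/H(F)}\int_{H(\A)}|\mathbf F|(zx^{-1}\gamma y)\,dy\,dz\,dx .
\]
The integral over $H(F_\fq)$ vanishes unless $zx_\fq^{-1}\gamma\in JJ^{-1}H(F_\fq)$. In that case we bound it by Theorem \ref{thm:local}(ii).
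\end{proof}

\begin{lemma}\label{lem:count}
Uniformly in $x\in H(\A)$ and $g\in G(F_\fq)$,
\[
\sum_{\gamma\in G(F)/H(F)}1_{g\Omega H(F_\fq)}(x_\fq^{-1}\gamma)\,w(x^{-1}\gamma)\ll\|\mathbf A\|_{L^1}^2 .
\]
\end{lemma}

\begin{proof}
Let $\Omega'$ be the product of $\Omega$ and a fixed compact neighbourhood of the identity in $H(F_\fq)$. After folding, the sum is
\[
\ll\int_{[H]}\sum_{\gamma\in G(F)}(1_{g\Omega'}\otimes|\mathbf F^\fq|)(x^{-1}\gamma y)\,dy .
\]
Decompose $\mathbf A*\mathbf A^*$ into cosets of the maximal compact subgroup. This bounds $1_{g\Omega'}\otimes|\mathbf F^\fq|$ by a sum $\sum_ic_i1_{g_i\mathcal K}$, where $\mathcal K\subset G(\A)$ is a fixed compact set and $\sum c_i\ll\|\mathbf A\|_{L^1}^2$. The number of $\gamma$ with $x^{-1}\gamma y\in g_i\mathcal K$ is at most $\#(G(F)\cap y\mathcal K^{-1}\mathcal Ky^{-1})$. This is $O(1)$, because $[H]$ is compact.
\end{proof}

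\subsection{Proof of Theorem \ref{thm:main}(ii)}
Take for $\mathbf A$ the unit element. Theorem \ref{thm:local}(iii) and the two lemmas give $I(G(F))\ll T^\eps\nu\cN$. By \eqref{eq:pretrace}, $\cL(\pi,\sigma)\ll T^\eps\cN$. Now take $c$ close to $1/26$. \qed

\subsection{Proof of Theorem \ref{thm:main}(i)}
Take $c=0$, so that $\cN\asymp T^{n(n+1)/2}$. Let $L$ be a fixed positive power of $T$. Put $\mathbf A=\sum_\fp C_\fp$, where $\fp$ runs over the split primes of norm in $[L,2L]$ and $C_\fp$ is given by Lemma \ref{lem:amp}. Then
\[
\lambda_\pi(\mathbf A)\gg T^{-\eps}L,\qquad\|\mathbf A\|_{L^1}\ll L^{n+1}.
\]

Let $Z$ be the center of $G$, and put $\Gamma_0=Z(F)H(F)$. By unfolding,
\[
I(\Gamma_0)=\sum_{\zeta\in Z(F)}\int_{H(\A)}\mathbf F(\zeta y)\langle\sigma(y)\Psi,\Psi\rangle\,dy .
\]
Expand $\mathbf A*\mathbf A^*$ as a sum over pairs $(\fp,\fp')$. Pairs with $\fp\neq\fp'$ contribute nothing, since $m_j(C_\fp)=0$. For $\fp=\fp'$, only $O(1)$ elements $\zeta$ occur. For each of them, the factor at $\fq$ is $O(T^\eps\nu\cN)$ by Theorem \ref{thm:local}(ii), and the product of the other factors is $O(1)$ by Lemma \ref{lem:amp}. Thus $I(\Gamma_0)\ll T^\eps\nu\cN L$.

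Now let $\gamma\notin\Gamma_0$, and write $\gamma e=ae+e'$ with $0\neq e'\in W$. Then $1-t(\gamma)=\langle e',e'\rangle/\langle e,e\rangle$, and this element of $F$ is nonzero because $W$ is anisotropic. If $w(x^{-1}\gamma)\neq0$, then the support condition in Lemma \ref{lem:amp} gives $\prod_{\fp\neq\fq}|1-t(\gamma)|_\fp\ll L^4$. By the product formula, $|1-t(\gamma)|_\fq\gg L^{-4}$. We insert this in Theorem \ref{thm:local}(iv) and apply Lemmas \ref{lem:schur} and \ref{lem:count}. With \eqref{eq:pretrace}, we obtain
\[
\cL(\pi,\sigma)\ll T^{n(n+1)/2+\eps}\Big(L^{-1}+L^{2n}\min\big(T^{-1/2}L^2,\ T^{-k(k+1)/(8n)}L^{4k}\big)\Big).
\]
The first term of the minimum allows $L=T^{1/(4n+6)}$. The second allows $L=T^{1/128}$, because $k\geq(n+1)/2$ and so
\[
\frac{k(k+1)}{8n(2n+4k+1)}\geq\frac{(n+1)(n+3)}{32n(4n+3)}>\frac1{128}. \tag*{\qed}
\]

\section{Norms adapted to the walls}\label{sec:norms}

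The rest of the paper proves Theorem \ref{thm:local}. Put $R=\h^{-c}$, so that $R^d=T^c$ and $1\leq R\leq\h^{-1/26}$.

\subsection{A norm on the centralizer}

\begin{lemma}\label{lem:order}
There is a Euclidean norm $\|\cdot\|$ on the algebra $\C[\tau]\cong\C[X]/P$ such that
\[
\|xx'\|\ll\|x\|\,\|x'\|,\qquad\|x\|\ll|x|\ll R\|x\|,
\]
and such that $\cU:=\{x\in\fg_\tau:\|x\|\leq1\}$ satisfies
\begin{equation}\label{eq:volU}
\vol(\cU)\asymp\prod_{i=1}^{n+1}\big(R^{-1}+|P'(a_i)|\big)^{-d/2}\asymp T^{n(n+1)/2}/\cN .
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho_i\in[0,1]$ be the least $\rho\geq0$ with $\prod_{j\neq i}(|a_i-a_j|+\rho)\geq1/R$. For a set $C$ of indices, put $\rho_C=\max_{i\in C}\rho_i$. Starting from singletons, merge two sets $C,C'$ whenever $|a_i-a_j|\leq\max(\rho_C,\rho_{C'})$ for some $i\in C$ and $j\in C'$. We end with the finest partition for which no merger is possible, so the result does not depend on the order of the mergers.

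Each part $C$ has diameter $O(\rho_C)$ and is at distance more than $\rho_C$ from all other roots. If $\rho_C=0$, then $C$ is a singleton. For each $i\in C$,
\begin{equation}\label{eq:gamma}
\gamma_i:=\rho_C^{\#C-1}\prod_{j\notin C}|a_i-a_j|\asymp\prod_{j\neq i}(|a_i-a_j|+\rho_C)\asymp R^{-1}+|P'(a_i)| .
\end{equation}
Indeed, the middle product is at least $|P'(a_i)|$. It changes by a bounded factor as $i$ runs over $C$, and it equals $\max(R^{-1},|P'(a_i)|)$ when $\rho_i=\rho_C$. This maximum is $R^{-1}$ if $\rho_C>0$.

Let $P_C=\prod_{i\in C}(X-a_i)$, and let $a_C$ be the mean of its roots. Expand $x\bmod P_C$ in the basis $((X-a_C)/\rho_C)^j$, $0\leq j<\#C$. Define $\|x\|$ to be the Euclidean norm of all the resulting coefficients, as $C$ varies. In the variable $(X-a_C)/\rho_C$, the roots of $P_C$ are bounded. This gives $\|xx'\|\ll\|x\|\|x'\|$ and $\|x\|\ll|x|$.

For $i\in C$ and $j\notin C$, the inverse of $X-a_j$ modulo $P_C$ is
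\[
-\frac{P_C(X)-P_C(a_j)}{(X-a_j)P_C(a_j)} .
\]
By the separation of the parts, its coefficients in our basis are $O(|a_i-a_j|^{-1})$. Write $x=\sum_Cx_CP/P_C$, where $\deg x_C<\#C$ and $x_C\equiv x(P/P_C)^{-1}\bmod P_C$. Then $|x_C|\ll\|x\|/\gamma_i$, so $|x|\ll R\|x\|$ by \eqref{eq:gamma}.

The passage from the usual coefficients of $x$ to the new ones has determinant of modulus
\[
\prod_C\rho_C^{\binom{\#C}2}\prod_{\{C,C'\}}|\operatorname{Res}(P_C,P_{C'})|=\prod_i\gamma_i^{1/2}.
\]
If $d=2$, then $\fg_\tau=\C[\tau]$ and \eqref{eq:volU} follows. If $d=1$, then $\fg_\tau$ is the fixed space of an antilinear involution of $\C[\tau]$, which acts on the roots by $a\mapsto\bar a$ or by $a\mapsto-\bar a$. It permutes the parts, so it preserves the Euclidean norm in both coordinate systems. Again \eqref{eq:volU} follows.
\end{proof}

\subsection{A self-dual norm on the tangent space}
Let $\fg^\flat$ be the Euclidean orthogonal complement of $\fg_\tau$ in $\fg$, identified with $\fg/\fg_\tau$. It has dimension $dn(n+1)$ and carries the uniformly nondegenerate symplectic form $([Y,Y'],\tau)$.

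\begin{lemma}\label{lem:selfdual}
There is a Euclidean norm $\|\cdot\|_\flat$ on $\fg^\flat$ that is self-dual for this form and satisfies $R^{-1}|Y|\ll\|Y\|_\flat\ll R|Y|$. For $x\in\cU$, the operator $\ad x$ on $\fg/\fg_\tau$ has norm $O(1)$ with respect to it.
\end{lemma}

\begin{proof}
Give $\C^{n+1}$ the norm $\|xe\|=\|x\|$, for $x\in\C[\tau]$. The resulting Hilbert--Schmidt norm on $\fg$ is within a factor $O(R)$ of $|\cdot|$, and $\ad x$ is bounded for it when $x\in\cU$. Both properties pass to the quotient norm $N_1$ on $\fg/\fg_\tau$. They also pass to its symplectic dual $N_2$, because $\ad x$ is skew for the symplectic form.

By Williamson's normal form, there are symplectic coordinates in which
\[
N_1^2=\sum c_j(p_j^2+q_j^2),\qquad N_2^2=\sum c_j^{-1}(p_j^2+q_j^2).
\]
Put $\|\cdot\|_\flat^2=\sum(p_j^2+q_j^2)$. This norm is self-dual, and $\ad x$ is bounded for it by interpolation between weighted $\ell^2$-spaces. Finally, $\|\cdot\|_\flat^2\leq N_1N_2$ gives the upper bound, and the lower bound follows by duality.
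\end{proof}

\subsection{The cell}
Define a convex body and its rescaled polar by
\begin{align*}
\fj&=\{Y+x:\ Y\in\fg^\flat,\ \|Y\|_\flat\leq\h^{1/2},\ x\in\fg_\tau,\ |x|\leq\h^{1/4}\},\\
\Lambda&=\{\xi\in\fg:\ |(Y,\xi)|\leq\h\text{ for all }Y\in\fj\}.
\end{align*}
The body $\fj$ contains a ball of radius $\gg\h^{1/2}/R$. By self-duality, $\Lambda$ agrees up to bounded dilation with
\begin{equation}\label{eq:Lambda}
\{[Y,\tau]+\xi:\ Y\in\fg^\flat,\ \|Y\|_\flat\leq\h^{1/2},\ |\xi|\leq\h^{3/4}\}.
\end{equation}
We put
\[
r=\h^{1/2}R,\qquad\nu=\vol\{Y\in\fh:[Y,\tau]\in\Lambda\}.
\]
Thus $\Lambda$ lies in a ball of radius $O(r)$, and $\nu\gg\h^{\dim\fh}$.

For $Y,Y'\in\fj$ we have $|[Y,Y']|\ll\h^{3/4}R$ and $([Y,Y'],\tau)\ll\h$. Since $R\leq\h^{-1/26}$, it follows that
\begin{equation}\label{eq:brackets}
[Y,Y']\in\h^{1/8}\fj,\qquad([Y,Y'],\omega)\ll\h\quad\text{if }|\omega-\tau|\ll\h^{2/5}.
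\end{equation}

\begin{lemma}\label{lem:preserve}
Let $g=\exp Y$ with $Y\in\fj\cap\fg^\flat$, or let $g=\exp x$ with $x\in\cU$. Then $g$ maps $\tau+O(\Lambda)$ into $\tau+O(\Lambda)$.
\end{lemma}

\begin{proof}
In the first case, $g(\tau+\xi)=\tau+\xi+[Y,\tau]+O(r^2)$ for $\xi\in O(\Lambda)$, and $r^2\leq\h^{3/4}$. In the second case, $g$ fixes $\tau$ and acts boundedly on $(\fg/\fg_\tau,\|\cdot\|_\flat)$. By \eqref{eq:Lambda}, it remains to consider $g\xi$ for $|\xi|\ll\h^{3/4}$. Since $g$ centralizes $\fg_\tau$, the difference $g\xi-\xi$ annihilates $\fg_\tau$, so it equals $[Y,\tau]$ with $Y\in\fg^\flat$. Lemma \ref{lem:order} gives $|g^{\pm1}|\ll R$. Hence $\|Y\|_\flat\ll R^3\h^{3/4}\leq\h^{1/2}$.
\end{proof}

\section{Construction of analytic test vectors}\label{sec:vectors}

\subsection{Sobolev norms}
In this section, $\omega$ denotes an element of $\fg$ with $|\omega-\tau|\ll\h^{2/5}$. For $Y\in\fg$, put $Y^\omega=\pi(Y)-i(Y,\omega)/\h$. Choose a basis $Y_1,\dots,Y_N$ of $\fg$ whose symmetric convex hull agrees with $\fj$ up to bounded dilation. A \emph{word} is a product of operators $Y_i^\omega$. For fixed $A\geq2N_0$, put
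\[
\cS_A^\omega(v)^2=\sum_{\substack{\text{words }D\\\text{of length}\leq A}}\|Dv\|^2,\qquad M_A(\omega)=\sup_{v\neq0}\frac{\|\ell v\|}{\cS_A^\omega(v)} .
\]
Then $M_A(\omega)$ is nonincreasing in $A$. By \eqref{eq:apriori}, $M_{2N_0}(\omega)\ll\h^{-O(1)}$.

By \eqref{eq:brackets}, the scalar $i$ and the $Y_j^\omega$ span a Lie algebra with bounded structure constants, and the constants that multiply the $Y_j^\omega$ are $O(\h^{1/8})$. In particular, $\exp(Y^\omega)$ is bounded for $\cS_A^\omega$ when $Y\in O(\fj)$. For $b\in C_c^\infty(\R^N)$ supported in a fixed ball, put
\[
K_\omega(b)=\int_{\R^N}b(t)\exp\Big(\sum t_jY_j^\omega\Big)\,dt .
\]
The Baker--Campbell--Hausdorff formula shows that such operators are closed under products, adjoints and multiplication by the $Y_j^\omega$. Each of these operations is bounded in terms of the derivatives of $b$, uniformly in $\h$.

\begin{lemma}\label{lem:HS}
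For each word $D$ of fixed length, the Hilbert--Schmidt norm $\|DK_\omega(b)\|_2$ is bounded by a constant times some fixed $C^k$-norm of $b$.
\end{lemma}

\begin{proof}
By the closure properties, it suffices to bound $\tr K_\omega(b)$. By (B), this trace is $\h^{-\frac12\dim\fg^\flat}$ times an integral over $\xi\in\h\mathcal O_\pi$. The integrand is bounded, and decays rapidly in the norm of $\xi-\omega$ whose unit ball is $\Lambda$. Outside a fixed small neighbourhood of $\tau$, the integral is negligible. Inside it, we parametrize the orbit by $\fg^\flat$. The projection of $\Lambda$ to $\fg^\flat$ is comparable to the $\|\cdot\|_\flat$-ball of radius $\h^{1/2}$, which has volume $\asymp\h^{\frac12\dim\fg^\flat}$ by self-duality.
\end{proof}

\subsection{Invariant polynomials}\label{sec:invariants}
For a real polynomial $p$ on $\fg$ of degree at most $n+1$, let $\hat p$ be the operator obtained by symmetrization from the rule $(Y,\cdot)\mapsto-i\h\pi(Y)$. We use three facts.
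\begin{enumerate}[(P1)]
\item If $p\ll1$ on $\omega+\Lambda$, then $\hat p$ is a linear combination of words of length at most $n+1$, with bounded coefficients. Indeed, symmetrization commutes with translation, and it sends the coordinate $(Y_j,\xi-\omega)/\h$ to $-iY_j^\omega$.
\item If $p$ is $G$-invariant, then $\hat p$ is a real scalar of the form $p(\tau)+O(\h|p|)$. This follows from (B), because the Harish-Chandra isomorphism inverts symmetrization up to terms of lower order.
\item If $p(\xi)$ is an $H$-invariant function of $\xi_H$, then for the same reason $\ell\circ\hat p$ is $\ell$ times a real scalar of the form $p(\tau)+O(\h|p|)$.
\end{enumerate}

Write $x\in\fg_\tau$ as $\phi'(\tau)$, where $\phi$ is a polynomial of degree at most $n+1$ with $|\phi|\ll|x|$. Then $p_x(\xi):=\operatorname{Re}\tr\phi(\xi)$ is $G$-invariant, has size $O(|x|)$, and has differential $(x,\cdot)$ at $\tau$. In the same way, each $y\in\fh_{\tau_H}$ gives a polynomial $p_y$ of the kind in (P3).

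\subsection{A lower bound for the local period}

\begin{proposition}\label{prop:lower}
For all fixed $A\geq2N_0$ and $\eps>0$, we have $M_A(\tau)^2\gg\h^\eps\nu$.
\end{proposition}

\begin{proof}
Fix $\eta>0$ small in terms of $A$ and $\eps$. Fix $b\in C_c^\infty(\R^N)$ equal to $1$ near the origin, and write $K_\omega=K_\omega(b)$.

\smallskip
\emph{Step 1: decomposition into cells.} The $\omega$-integral in \eqref{eq:op} decays rapidly for $|Y|>\h^{3/5}$, while $\fj$ contains a ball of radius $\h^{0.54}$. By \eqref{eq:apriori}, we may therefore replace $\chi(\sum t_jY_j)$ by $b(t)$ at negligible cost in $\theta$. Since $\vol(\fj)\vol(\Lambda)\asymp\h^{\dim\fg}$, the estimate \eqref{eq:relchar} gives
\begin{equation}\label{eq:cells}
\h^{\frac25\dim\fh}\ll\frac1{\vol(\Lambda)}\int a(\omega)|\theta(K_\omega)|\,d\omega .
\end{equation}

\smallskip
\emph{Step 2: the contribution of one cell.} We claim that for each fixed $A'\geq2N_0$,
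\begin{equation}\label{eq:onecell}
\theta(K_\omega)\ll\h^{-\eta}M_{A'}(\omega)^2+(\text{negligible}).
\end{equation}
Fix $\eta'>0$ small in terms of $\eta$ and $A'$. Let $K_0=K_\omega(b_0)$, where $b_0$ is a nonnegative bump of integral one and width $\h^{\eta'}$. For each fixed $B$ we have $\cS_B^\omega((1-K_0)v)\ll\h^{\eta'}\cS_{B+1}^\omega(v)$. So \eqref{eq:apriori} gives
\[
\theta((1-K_0)^jK_\omega)\ll\h^{j\eta'-O(1)},
\]
with the $O(1)$ independent of $j$. We take $j$ fixed and large. The difference $K_\omega-(1-K_0)^jK_\omega$ equals $K_0K_1K_\omega$ with $\|K_1\|\ll1$. By (C) and Cauchy--Schwarz,
\[
\theta(K_0K_1K_\omega)\ll\|\ell K_0\|_2\,\|\ell K_\omega^*\|_2 .
\]
For any smoothing operator $K$ we have $\|\ell K\|_2^2\leq M_{A'}(\omega)^2\sum_D\|DK\|_2^2$, summed over words of length at most $A'$. Now \eqref{eq:onecell} follows from Lemma \ref{lem:HS}.

\smallskip
\emph{Step 3: most cells are negligible.} Let $\Sigma=\tau+[\fh,\tau]+\h^{-\eta}\Lambda$, and suppose that $\omega\notin\Sigma$. By duality of convex sets, some $Y\in\fj$ annihilates $[\fh,\tau]$ and satisfies $|(Y,\omega-\tau)|\geq\h^{1-\eta}$. By (A), $Y=x+y$ with $x\in\fg_\tau$ and $y\in\fh_{\tau_H}$, both of size $O(\h^{1/4})$.

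Put $p=(p_x+p_y)/\h$, so that $|p|\ll\h^{-3/4}$. By Taylor's theorem,
\begin{align*}
p(\omega)-p(\tau)&=(Y,\omega-\tau)/\h+O(\h^{-3/4+4/5}),\\
p(\omega+\xi)-p(\omega)&=(Y,\xi)/\h+O(\h^{-3/4+2/5}r)\ll1\qquad(\xi\in\Lambda).
\end{align*}
By (P1), $\hat p=p(\omega)+D$, where $D$ is a bounded combination of words of length at most $n+1$. By (P2) and (P3), $\ell\hat p=(p(\tau)+O(1))\ell$. Hence $\|\ell v\|\ll\h^\eta\|\ell Dv\|$ for all $v$, and so $M_{A'+n+1}(\omega)\ll\h^\eta M_{A'}(\omega)$. Iterating this and using \eqref{eq:onecell}, we see that $\theta(K_\omega)$ is negligible.

\smallskip
\emph{Step 4: the pigeonhole principle.} Let $\Lambda'$ be the image of $\Lambda$ in $\fg/[\fh,\tau]$. As for any symmetric convex body, $\vol(\Lambda')\vol(\Lambda\cap[\fh,\tau])\asymp\vol(\Lambda)$. So the part of the support of $a$ that lies in $\Sigma$ has volume
\[
\ll\h^{\frac25\dim\fh-O(\eta)}\vol(\Lambda)/\nu .
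\]
By \eqref{eq:cells}, \eqref{eq:onecell} and Step 3, there is $\omega\in\Sigma$ with $M_A(\omega)^2\gg\h^{O(\eta)}\nu$.

\smallskip
\emph{Step 5: moving $\omega$ to $\tau$.} We have $\omega\in\tau+[Y,\tau]+\h^{-\eta}\Lambda$ for some $Y\in\fh$ with $|Y|\ll\h^{2/5}$. Put $s=\exp Y$. Then $s\tau-\omega\in O(\h^{-\eta}\Lambda)$, since $\h^{4/5}\leq\h^{3/4}$. Also $s\fj\subset O(\fj)$, since $\h^{2/5+1/4}\leq\h^{1/2}/R$. Thus $\cS_A^\tau(\pi(s)^{-1}v)\ll\h^{-A\eta}\cS_A^\omega(v)$, while $\|\ell\pi(s)^{-1}v\|=\|\ell v\|$. We conclude that $M_A(\tau)\gg\h^{A\eta}M_A(\omega)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}(i)}\label{sec:defJ}
Fix $\eta>0$ small in terms of $\eps$ and $c$. Put $\zeta=\h^\eta R^{-2}$ and
\begin{align*}
J&=\{\exp(Y)\exp(x):\ Y\in\h^\eta\fj\cap\fg^\flat,\ x\in\h^\eta\cU\},\\
\cZ&=\{\exp y:\ y\in\fh_{\tau_H},\ |y|\leq\zeta\}.
\end{align*}
We give $\cZ$ the normalized Haar measure of the abelian group $H_{\tau_H}$.

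Fix $B$ large in terms of $\eta$. For each fixed $A$, the number $M_A(\tau)$ lies between two powers of $\h$ that do not depend on $A$, by Proposition \ref{prop:lower} and \eqref{eq:apriori}. So there is $A=O(1)$ with $M_A(\tau)\leq\h^{-\eta/2}M_{A+B}(\tau)$. Choose $v$ with $\cS^\tau_{A+B}(v)=1$ and $\|\ell v\|\geq\frac12M_{A+B}(\tau)$. Then $\|v\|\leq1$, and
\begin{equation}\label{eq:extremal}
\|\ell v\|^2\gg T^{-\eps}\nu,\qquad\|\ell Dv\|\leq2\h^{-\eta/2}\|\ell v\|
\end{equation}
for all words $D$ of length at most $B$. From now on, words are formed with $\omega=\tau$.

We claim that for $Y\in\fj$, $x\in\cU$, and $y\in\fh_{\tau_H}$ with $|y|\leq R^{-2}$,
\begin{equation}\label{eq:equiv}
\pi(Y)=ic_Y+D_Y,\qquad\pi(x)=ic_x+D_x,\qquad\sigma(y)\ell=ic_y\ell+\ell D_y .
\end{equation}
Here the $c$'s are real and depend linearly on their subscripts, and the $D$'s are bounded combinations of words of length at most $n+1$. The first identity is the definition of $Y^\tau$. By (P1)--(P3), the others will follow once we show that
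\[
q_x(\xi):=\h^{-1}\big(p_x(\xi)-p_x(\tau)-(x,\xi-\tau)\big)
\]
and the analogous polynomial $q_y$ are bounded on $\tau+\Lambda$.

For $q_y$, Taylor's theorem gives the bound $\h^{-1}|y|r^2\leq1$. For $q_x$, let $Y\in\fj\cap\fg^\flat$. The invariance of $p_x$ and Lemma \ref{lem:selfdual} give
\[
q_x(\exp(Y)\tau)=-\frac{([[x,Y],Y],\tau)}{2\h}+O(\h^{-1}Rr^3)\ll1 .
\]
By \eqref{eq:Lambda}, each point of $\tau+\Lambda$ is within $O(\h^{3/4})$ of $\exp(Y)\tau$ for some $Y\in O(\fj)\cap\fg^\flat$. The gradient of $q_x$ in this region is $O(\h^{-1}Rr)$, and $\h^{-1}Rr\h^{3/4}\leq1$. This proves \eqref{eq:equiv}.

Let $g=\exp(\h^\eta Y)\exp(\h^\eta x)\in J$, and put $\psi_G(g)=e^{-i\h^\eta(c_Y+c_x)}$. (The pair $(Y,x)$ is determined by $g$; see \S\ref{sec:proofii}.) Then
\[
\psi_G(g)\pi(g)v=\exp(\h^\eta D_Y)\exp(\h^\eta D_x)v .
\]
Expand both exponentials to order $j$ by Taylor's formula, the right one first. The group elements in the remainders have size $\h^{-O(1)}$. So by \eqref{eq:apriori}, the remainders have image $O(\h^{j\eta-O(1)})$ under $\ell$, with the $O(1)$ independent of $j$. We take $j$ large, and $B\geq2j(n+1)$. The other terms are controlled by \eqref{eq:extremal}, and we get
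\[
\psi_G(g)\,\ell\pi(g)v=\ell v+O(\h^{\eta/2}\|\ell v\|).
\]
Put $f=\psi_G1_J/\vol(J)$. Then $\ell\pi(f)v=\ell v+O(\h^{\eta/2}\|\ell v\|)$.

Put $u_0=\ell v/\|\ell v\|$ and $\psi(\exp y)=e^{-ic_y}$. By \eqref{eq:extremal}, \eqref{eq:equiv} and the unitarity of $\sigma$, we have $u=u_0+O(\h^{\eta/2})$. Therefore
\[
|\cQ(\pi(f)v\otimes u)|=|\langle\ell\pi(f)v,u\rangle|^2\gg\|\ell v\|^2\gg T^{-\eps}\nu. \tag*{\qed}
\]

\subsection{Proof of Theorem \ref{thm:local}(ii)}\label{sec:proofii}
The parametrization of $J$ is injective. Indeed, $g\tau$ determines $Y$, and the elements of $\h^\eta\cU$ have small eigenvalues. Since $G_\tau$ is abelian, Haar measure on $J$ is comparable to $dY\,dx$. By self-duality and \eqref{eq:volU},
\[
\vol(J)\gg\h^{O(\eta)}T^{-n(n+1)/2}\vol(\cU)\gg T^{-\eps}/\cN .
\]
The function $f*f^*$ is supported on $JJ^{-1}$ and bounded by $1/\vol(J)$. If $gy_1,gy_2\in JJ^{-1}$ with $y_1,y_2\in H$, then $s=y_1^{-1}y_2$ lies in $(JJ^{-1})^2$. By Lemma \ref{lem:preserve}, $s\tau\in\tau+O(\Lambda)$. By (A), $s=\exp Y$ with $Y\in\fh$ and $|Y|\ll r$. Then $[Y,\tau]=s\tau-\tau+O(r^2)$ lies in $O(\Lambda)$. The set of such $s$ has volume $O(\nu)$. \qed

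\section{Volume bounds}\label{sec:volume}

\subsection{A factorization problem}
Let $\adj$ denote the adjugate matrix, so that $Q=e^*\adj(X-\tau)e$. For $g\in G$, write $ge=ae+w$ and $e^*g^{-1}=a'e^*+w^*$, with $e^*w=0$ and $w^*e=0$. Define the polynomials
\begin{align*}
\alpha_g&=e^*\adj(X-\tau)ge,&\beta_g&=e^*g^{-1}\adj(X-\tau)e,\\
Q_g&=e^*g^{-1}\adj(X-\tau)ge,&\kappa_g&=w^*\adj(X-\tau_H)w .
\end{align*}
They depend only on $gH$, and $Q_g$ is the characteristic polynomial of $(g^{-1}\tau)_H$. The degree of $\kappa_g$ is at most $n-1$, and its coefficient of $X^{n-1}$ is $w^*w=1-t(g)$.

Put $\mathcal R=(X-\tau)^{-1}$. The formula for the inverse of a block matrix says that
\[
\mathcal R=\big((X-\tau_H)^{-1}\oplus0\big)+\frac{(\mathcal Re)(e^*\mathcal R)}{e^*\mathcal Re}.
\]
Pairing with $e^*g^{-1}$ and $ge$, and clearing denominators, we obtain
\begin{equation}\label{eq:identity}
\alpha_g\beta_g=QQ_g-P\kappa_g .
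\end{equation}
Block inversion also gives $\alpha_g=aQ+e^*\tau\adj(X-\tau_H)w$, and there is a similar formula for $\beta_g$.

View $z\in H_{\tau_H}$ as a unit of $\C[\tau_H]=\C[X]/Q$. Replacing $g$ by $zg$ fixes $a$, $a'$ and $\kappa_g$. Since $\adj(X-\tau_H)\tau_H\equiv X\adj(X-\tau_H)\bmod Q$, we have
\begin{equation}\label{eq:action}
\alpha_{zg}\equiv z\alpha_g,\qquad\beta_{zg}\equiv z^{-1}\beta_g\pmod Q .
\end{equation}
If $zg\in JJ^{-1}H$, then $Q_{zg}=Q+O(r)$ by Lemma \ref{lem:preserve}. So \eqref{eq:identity} gives
\begin{equation}\label{eq:factor}
\alpha_{zg}\beta_{zg}=\Pi+O(r),\qquad\Pi:=Q^2-P\kappa_g .
\end{equation}
The polynomial $\Pi$ does not depend on $z$.

Suppose that $\cV(g)\neq0$. We replace $g$ by an element of $\cZ gH\cap JJ^{-1}$, which does not change $\kappa_g$ or $t(g)$. The original value $\cV(g)$ is then
\begin{equation}\label{eq:V}
\ll\zeta^{-dn}\vol\{z\in H_{\tau_H}:\ |z-1|\ll\zeta,\ \text{\eqref{eq:factor} holds}\}.
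\end{equation}
The substitution $z\mapsto z^{-1}$ interchanges the roles of $\alpha$ and $\beta$ in what follows.

\subsection{Polynomials with roots in a sublevel set}
Let $\Pi_0$ be a monic polynomial of degree $1\leq m\leq2n$ with bounded coefficients.

\begin{lemma}\label{lem:capacity}
Let $1\leq k\leq n$. The set of $s\in\C^k$ with $\Pi_0(s_i)\ll r$ for all $i$ is covered by $O(1)$ polydiscs. On each of them, if $\rho_1,\dots,\rho_k$ are its radii, then
\[
\rho_1\cdots\rho_k\prod_{i<j}|s_i-s_j|\ll r^{k(k+1)/(2m)} .
\]
\end{lemma}

\begin{proof}
Let $b_1,\dots,b_m$ be the roots of $\Pi_0$. Define $\rho(l)\in(0,r^{1/m}]$ by
\[
\prod_{l'=1}^m\big(|b_l-b_{l'}|+\rho(l)\big)=r .
\]
If $b_l$ is the root nearest to $s$, then $|s-b_{l'}|\gg|b_l-b_{l'}|+|s-b_l|$ for all $l'$. So $\Pi_0(s)\ll r$ forces $|s-b_l|\ll\rho(l)$. This gives a covering by polydiscs indexed by tuples $(l_1,\dots,l_k)$.

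The triangle inequality gives $|\rho(l)-\rho(l')|\leq|b_l-b_{l'}|$. So $D(l,l'):=|b_l-b_{l'}|+\rho(l)+\rho(l')$ satisfies $\prod_{l'}D(l,l')\asymp r$ for each $l$. Let $\mathsf m_l$ be the uniform probability measure on the circle $|s-b_l|=\rho(l)$. Its potential is $\log\max(|s-b_l|,\rho(l))$, whence
\[
\iint\log|s-s'|\,d\mathsf m_l(s)\,d\mathsf m_{l'}(s')=\log D(l,l')+O(1).
\]
For a real combination $\mathsf m$ of these measures with total mass zero, we have $\iint\log|s-s'|\,d\mathsf m\,d\mathsf m\leq0$ \cite[Lemma I.1.8]{ST}. Taking $\mathsf m=\sum_i\mathsf m_{l_i}-\frac km\sum_l\mathsf m_l$, we get
\[
\sum_{i,j}\log D(l_i,l_j)-\frac{2k^2}m\log r+\frac{k^2}m\log r\leq O(1).
\]
That is, $\prod_i\rho(l_i)\prod_{i<j}D(l_i,l_j)^2\ll r^{k^2/m}$. We multiply this by $\prod_i\rho(l_i)\leq r^{k/m}$ and take the square root.
\end{proof}

For $s\in\C^p$, put $\phi_s=\prod_{i=1}^p(X-s_i)$.

\begin{lemma}\label{lem:measure}
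Let $1\leq k\leq p\leq n$. Let $\mathcal E$ be a real semialgebraic set, of bounded complexity, of pairs $(z,s)\in H_{\tau_H}\times\C^p$ such that
\[
|z-1|\ll\zeta,\qquad\Pi_0(s_i)\ll r\ \ (1\leq i\leq p),\qquad\alpha_{zg}\neq0,\qquad\phi_s\mid\alpha_{zg}.
\]
Suppose that at each smooth point of $\mathcal E$ there are orthonormal $\C$-linear forms $l_1,\dots,l_k$ on $\C[X]/Q$, and $\C$-linear forms $l_j'$ of norm at most $K$, such that $l_j(dz)=l_j'(d\phi_s)$ on the tangent space. Then the projection of $\mathcal E$ to $H_{\tau_H}$ has volume
\[
\ll\zeta^{dn}\Big((K/\zeta)^kr^{k(k+1)/(2m)}\Big)^d .
\]
\end{lemma}

\begin{proof}
Let $z_1,\dots,z_n$ be the coefficients of $z$. Near the identity, Haar measure on $H_{\tau_H}$ is comparable to $|dz_1\wedge\dots\wedge dz_n|^d$. The projection has finite fibres, so it suffices to integrate this density over the strata of $\mathcal E$ of dimension $dn$. When $d=2$, these are complex manifolds almost everywhere.

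Consider the Jacobian matrix of $s\mapsto\phi_s$. Its $k\times k$ minors with column set $I$ are polynomials in $s$ that vanish when $s_i=s_j$ for distinct $i,j\in I$. So they are bounded multiples of the Vandermonde determinant $\Delta(s_I)$. Complete the $l_j$ to an orthonormal basis. We see that, pointwise on $\mathcal E$, the form $dz_1\wedge\dots\wedge dz_n$ is a combination with coefficients $O(K^k)$ of the forms
\[
\Delta(s_I)\,ds_I\wedge dz_{I'},\qquad\#I=k,\quad\#I'=n-k .
\]

Restrict $s_I$ to one polydisc from Lemma \ref{lem:capacity}. The integral of $|ds_I\wedge dz_{I'}|^d$ is then $O((\rho_1\cdots\rho_k\zeta^{n-k})^d)$. For $d=2$, this follows from the change of variables formula for the map $(s_I,z_{I'})$, because a fibre of a semialgebraic map of bounded complexity has $O(1)$ isolated points. For $d=1$, we first split each of the $n$ coordinates into real and imaginary parts, and argue in the same way with the resulting maps to $\R^n$. Lemma \ref{lem:capacity} completes the proof.
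\end{proof}

\subsection{Proof of Theorem \ref{thm:local}(iii)}
\emph{The support of $\cV$.} Let $g\in JJ^{-1}$. Then $g=\exp(Y)g'\exp(Y')$, with $|Y|,|Y'|\ll r$ and $g'\in\exp(2\h^\eta\cU)$. Thus $|g'^{\pm1}|\ll R$. For $z\in\cZ$, the conjugate of $z^{-1}\exp(Y)$ by $g'$ is $1+O(R^2(\zeta+r))$, which is close to $1$. The body $\cU$ contains a ball of radius $\gg1$, so it is covered by $O(\vol\cU)$ unit balls. Hence, for a suitable fixed $\Omega$, the support of $\cV$ is covered by $M$ sets $g_j\Omega H$, where
\[
M\ll\vol(\cU)\ll R^{d(n+1)/2}.
\]
Fix a large constant $C_0$. We will show that $g$ lies in $\Omega H$ if $|\kappa_g|\leq C_0$ (after enlarging $\Omega$), and that \eqref{eq:V} is $O(R^{-d(n+1)/2})$ otherwise. This suffices.

\smallskip
\emph{The case $|\kappa_g|\leq C_0$.} We have $ge=g'e+O(rR)$. Evaluating at the root $a_1$ of $P$ gives $\alpha_g(a_1)=g'(a_1)Q(a_1)+O(rR)$, where $g'(a_1)$ is an eigenvalue of $g'$ and so is close to $1$. Hence $|\alpha_g|\gg1$, and likewise $|\beta_g|\gg1$. By \eqref{eq:identity}, $|\alpha_g||\beta_g|\ll1$. So $\alpha_g$ and $\beta_g$ are bounded. Since $e^*$ and $e$ are cyclic, $ge$ and $e^*g^{-1}$ are bounded too. Thus $gH$ lies in a fixed compact subset of $G/H$.

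\smallskip
\emph{The case $|\kappa_g|>C_0$.} Let $\mathcal D$ be the $\varrho$-neighbourhood of the set of roots of $P$. We can choose $\varrho\asymp1$ so that $\mathcal D$ is at distance $\gg1$ from the roots of $Q$, and its boundary is at distance $\gg1$ from the roots of $P\kappa_g$. These constants do not depend on $C_0$. Then $|P\kappa_g|\gg|\kappa_g|$ pointwise on a neighbourhood of $\partial\mathcal D$ of width $\gg1$.

Since $C_0$ is large, $\Pi$ has no root in that neighbourhood. By Rouch\'e's theorem, $\Pi$ and every polynomial $\Pi+O(r)$ have the same number $m$ of roots in $\mathcal D$ as $P\kappa_g$. In particular, $m\geq n+1$. Let $\Pi_0$ be the monic factor of $\Pi$ with these $m$ roots. The roots of $\Pi/\Pi_0$ are at distance $\gg1$ from $\mathcal D$, so $|\Pi/\Pi_0|\gg|\Pi|\gg1$ on $\mathcal D$.

Put $k=\lceil m/2\rceil$. If \eqref{eq:factor} holds, then $\alpha_{zg}$ or $\beta_{zg}$ has at least $k$ roots in $\mathcal D$. By symmetry we treat the first case. Call such roots $s_1,\dots,s_k$. They satisfy $\Pi_0(s_i)\ll r$. Let $\mathcal E$ be the set of resulting pairs $(z,s)$.

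The polynomial $\phi_s$ is invertible modulo $Q$, with bounded inverse. Put $z'=z/\phi_s\in\C[X]/Q$. By \eqref{eq:action}, $z'$ lies in the affine space
\[
\mathcal A=\{z':\ z'\alpha_g\equiv aX^{n-k}+(\text{lower terms})\bmod Q\},
\]
which does not depend on $(z,s)$. We claim that $\dim_\C\mathcal A=n-k$. The greatest common divisor of $\alpha_g$ and $Q$ divides the nonzero polynomial $\alpha_{zg}/\phi_s$, so it has degree $j\leq n-k$. Multiplication by $\alpha_g$ on $\C[X]/Q$ has a kernel of dimension $j$. Its image meets the polynomials of degree less than $n-k$ in dimension $n-k-j$. This proves the claim.

On $\mathcal E$ we have $dz=z'\,d\phi_s+\phi_s\,dz'$. Take for $l_1,\dots,l_k$ orthonormal forms that annihilate $\phi_s$ times the tangent space of $\mathcal A$. Then Lemma \ref{lem:measure} applies with $p=k$ and $K\ll1$. Since $m\leq2k$, we find that \eqref{eq:V} is $O((r^{1/4}/\zeta)^{dk})$. Because $c<1/26$ and $\eta$ is small,
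\[
r^{1/4}/\zeta=\h^{1/8-\eta}R^{9/4}\leq R^{-1}.
\]
As $k\geq(n+1)/2$, this gives the required bound. \qed

\subsection{Proof of Theorem \ref{thm:local}(iv)}
Now $R=1$, $r^d=T^{-1/2}$ and $\zeta=\h^\eta$. The sets $J$ and $\cZ$ lie within $O(\h^\eta)$ of the identity, which gives the claim about the support. As before, we may assume that $g\in JJ^{-1}$.

\smallskip
\emph{The first bound.} Let $Z_H$ be the center of $H$. By \cite[Theorems 15.2 and 16.1]{N1}, for $g_0\in G$ near the identity, the set of $z_0\in Z_H$ near the identity with $\operatorname{dist}(g_0z_0\tau,H\tau)\ll r$ has volume $O(r^d/d_H(g_0))$. Here $d_H(g_0)\asymp(|w|+|w^*|)^d$, where $w,w^*$ are attached to $g_0$ as above. In particular, $d_H(g_0)\gg|1-t(g_0)|_\fq^{1/2}$.

The condition $zg\in JJ^{-1}H$ implies $\operatorname{dist}(g^{-1}z^{-1}\tau,H\tau)\ll r$. Write $z^{-1}=z_1z_0$ with $z_0\in Z_H$, and apply the quoted bound to $g_0=g^{-1}z_1$, noting that $t(g_0)=t(g)$. Integrating over $z_1$ gives the first bound.

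\smallskip
\emph{The second bound.} Put $\kappa=\kappa_g$ and $k=\lfloor n/2\rfloor+1$. Since $|1-t(g)|\leq|\kappa|$, it suffices to prove the bound with $|\kappa|^d$ in place of $|1-t(g)|_\fq$. That bound is trivial when $|\kappa|\ll r$, so we may assume that $|\kappa|/r$ exceeds a large constant.

We claim that multiplication by $\alpha_g$ or by $\beta_g$ on $\C[X]/Q$ has at least $k$ singular values $\gg|\kappa|$. Suppose that each has at most $k-1$ singular values larger than $c_0|\kappa|$. The polynomials of degree less than $k$ form a space of dimension $k$. So it contains $\phi,\phi'$ of norm one with
\[
\alpha_g\phi\equiv O(c_0|\kappa|),\qquad\beta_g\phi'\equiv O(c_0|\kappa|)\pmod Q .
\]
The quotients by $Q$ are bounded, so multiplying gives $\alpha_g\beta_g\phi\phi'\equiv O(c_0|\kappa|)\bmod Q^2$. Now use \eqref{eq:factor} with $z=1$. Since $P$ has a bounded inverse modulo $Q^2$, we get
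\[
\kappa\phi\phi'\equiv O(c_0|\kappa|+r)\pmod{Q^2}.
\]
The left side has degree at most $n-1+2(k-1)<2n$, so it is already reduced modulo $Q^2$. Its norm is $\asymp|\kappa|$. For a small fixed $c_0$ this is a contradiction, and the claim follows.

By symmetry, assume that the claim holds for $\alpha_g$. The leading coefficients $a$ of $\alpha_{zg}$ and $t(g)$ of $\Pi$ are close to $1$. Put $\Pi_0=\Pi/t(g)$, which has degree $m=2n$, and write $\alpha_{zg}=a\phi_s$ with $s\in\C^n$. If \eqref{eq:factor} holds, then $\Pi_0(s_i)\ll r$ for all $i$. By \eqref{eq:action}, $a\,d\phi_s\equiv\alpha_g\,dz\bmod Q$. The singular value decomposition now shows that Lemma \ref{lem:measure} applies with $p=n$ and $K\ll1/|\kappa|$. So \eqref{eq:V} is
\[
\ll\Big((\zeta|\kappa|)^{-k}r^{k(k+1)/(4n)}\Big)^d\ll T^\eps\,\frac{T^{-k(k+1)/(8n)}}{|1-t(g)|_\fq^k}.
\]
This completes the proof of Theorem \ref{thm:local}, and with it the proof of Theorem \ref{thm:main}. \qed

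\end{document}
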